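\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage[colorlinks,citecolor=red]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\wpsi}{\widehat\psi}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Orthonormal wavelets, wavelet sets and measurable matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\psi$ be an orthonormal wavelet. Larson asked whether the support of $\wpsi$ must contain a wavelet set, that is, a measurable set which tiles both by translations and by dilations. We prove that it must. The result holds in every dimension, for every expansive real dilation matrix and for any finite number of generators. It has analogues for Parseval wavelets and for Gabor orthonormal bases. The main tool is a matching theorem: a measurable family of unitary matrices over a hyperfinite equivalence relation has a measurable perfect matching in its support. We also show that the hypothesis on the dilation cannot be removed, by constructing an orthonormal wavelet for a dilation of determinant one. This wavelet violates the Calder\'on sum formula conjectured by Bownik and Lemvig.
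\end{abstract}

\maketitle

{\bf Keywords:} Orthonormal wavelets, wavelet sets, common fundamental domains, measurable matchings.

\section{Introduction}

Let $A$ be an invertible real $d\times d$ matrix, and let $\Psi=\{\psi_1,\dots,\psi_q\}\subset L^2(\R^d)$. The {\it wavelet system} generated by $\Psi$ consists of the functions
$$
|\det A|^{j/2}\,\psi_l(A^jx-k),\qquad j\in\Z,\ k\in\Z^d,\ 1\le l\le q .
$$
We call $\Psi$ an {\it orthonormal wavelet} if this system is an orthonormal basis of $L^2(\R^d)$, and a {\it Parseval wavelet} if it is a tight frame with constant one. The matrix $A$ is {\it expansive} if all its eigenvalues have modulus greater than one. We do not assume that $A$ has integer entries, so other translation lattices are covered by a linear change of variables. Throughout, $B=A^t$, $\widehat f(\xi)=\int f(x)e^{-2\pi i\langle\xi,x\rangle}dx$ and $\supp f=\{f\ne0\}$. Relations between sets are understood up to null sets.

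\begin{definition}[Wavelet sets]
Measurable sets $W_1,\dots,W_q\subset\R^d$ form a {\it wavelet set} if each $W_l$ is a fundamental domain of $\Z^d$ and the sets $B^jW_l$, $j\in\Z$, $1\le l\le q$, partition $\R^d$.
\end{definition}

A wavelet set gives an orthonormal wavelet through $\wpsi_l=\chi_{W_l}$. Such sets were studied by Dai and Larson \cite{DL}, and they exist for every expansive dilation \cite{DLS}. In the other direction, every orthonormal wavelet satisfies
\begin{equation}\label{trans}
\sum_{k\in\Z^d}|\wpsi_l(\xi+k)|^2=1\quad a.e.,\qquad 1\le l\le q,
\end{equation}
and, when $A$ is expansive, the {\it Calder\'on formula} \cite{CCMW}
\begin{equation}\label{cald}
\sum_{l=1}^q\sum_{j\in\Z}|\wpsi_l(B^j\xi)|^2=1\quad a.e.
\end{equation}
For $q=1$ these identities say that the function $|\wpsi|^2$ tiles under both actions. Larson asked whether a set with the same property can be found in its support; see \cite{Lar} and the problem list of Bownik and Rzeszotnik \cite{BR}.

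\begin{problem}[Larson's Problem]\label{larson}
Let $\psi\in L^2(\R)$ be an orthonormal wavelet for the dilation $2$. Does $\supp\wpsi$ contain a wavelet set?
\end{problem}

The answer is known to be positive for wavelets that come from a multiresolution analysis (Rzeszotnik; see \cite{BR}), and for wavelets with sufficiently small frequency support (Rzeszotnik and Speegle \cite{RS}). If measurability is not required, then (\ref{trans}) and (\ref{cald}) already yield a simultaneous tile inside the support. For this result, and its version for two lattices, see Speegle \cite[Section 3]{Sp} and the reference given there. To our knowledge the measurable problem has remained open. Measurability is a real difficulty: Laczkovich \cite{Lac} found two group actions that have a common tiling function but no measurable common fundamental domain (Example \ref{exlac}). We shall get around this obstruction by using orthogonality.

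For Gabor systems, Lai and Mayeli \cite{LM} showed how orthogonality can force a common fundamental domain. They consider a bounded set whose normalized indicator function is an orthonormal window for a lower triangular lattice. They first show that the set multi-tiles by two lattices. Under an integrality assumption, they then pass to a lexicographically extreme overlap of the set with a translate. This overlap is too thin to satisfy the orthogonality relations, so the multiplicity is one. Problem \ref{larson} is an analogous question, where there is neither an indicator function nor any boundedness.

\medskip

\noindent{\bf Main Results of the paper.} Let $V=X\sqcup Y$ be a standard Borel space with a probability measure $\mu$. Let $\cR$ be a Borel equivalence relation on $V$ with countable classes. We assume that $\cR$ is {\it nonsingular}, meaning that the saturation of a null set is null. We also assume that $\cR$ is {\it hyperfinite}, meaning that off a null set it is an increasing union of Borel equivalence relations $\cR_n$ with finite classes. A {\it unitary kernel} is a Borel function $U:X\times Y\to\mathbb C$ which vanishes off $\cR$ and whose restriction to each class is a unitary matrix.

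\begin{lemma}[Key Lemma]\label{key}
Let $U$ be a unitary kernel. After removing an $\cR$-invariant null set, there is a Borel bijection $\sigma:X\to Y$ such that $U(x,\sigma(x))\neq0$ for all $x\in X$.
\end{lemma}

No invariant measure is assumed, and a row of $U$ may have infinitely many nonzero entries. Both points are needed for wavelets.

\begin{theorem}\label{main}
Let $\Psi$ be an orthonormal wavelet for $A$. Suppose that $A$ is expansive or, more generally, that (\ref{cald}) holds. Then there is a wavelet set $W_1,\dots,W_q$ with $W_l\subset\supp\wpsi_l$ for all $l$. In particular, Problem \ref{larson} has an affirmative answer.
\end{theorem}

It follows that the two notions of minimal frequency support compared in \cite{BR} coincide. Indeed, let $q=1$ and let $A$ be expansive. By (\ref{trans}) every frequency support has measure at least one, and by Theorem \ref{main} it contains one of measure exactly one. So it is minimal under inclusion if and only if it has measure one.

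The Key Lemma also applies to frames and to Gabor bases.

\begin{theorem}\label{parseval}
Let $\Psi$ be a Parseval wavelet for an expansive matrix $A$. Then there are measurable sets $W_l\subset\supp\wpsi_l$ such that each $W_l$ has disjoint $\Z^d$-translates and the sets $B^jW_l$ partition $\R^d$.
\end{theorem}

\begin{theorem}\label{gabor}
Let $\Lambda,\Gamma\subset\R^d$ be full-rank lattices, let $\Gamma^\perp$ be the dual of $\Gamma$, and let $g\in L^2(\R^d)$. Suppose that $\{e^{2\pi i\langle b,x\rangle}g(x-a):a\in\Lambda,\ b\in\Gamma^\perp\}$ is an orthonormal basis of $L^2(\R^d)$. Then $\supp g$ contains a measurable common fundamental domain of $\Lambda$ and $\Gamma$.
\end{theorem}

Bownik and Lemvig \cite{BL} conjectured that (\ref{cald}) holds for every orthonormal wavelet and every invertible $A$; see also \cite{BR}. This would make the hypothesis of Theorem \ref{main} superfluous. However, {\it the matrix $\operatorname{diag}(2,1/2)$ has an orthonormal wavelet and no wavelet set} (Example \ref{exdet}). So the conjecture is false, and the hypothesis cannot be dropped.

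To prove the Key Lemma, we regard $|U|^2$ as a fractional perfect matching of a bipartite graph. An extremal choice reduces the problem to a family of infinite paths of weight $1/2$. These play the role of a multi-tile of level two. We then separate the two halves of each path by a lexicographically extreme cut. The overlap across this cut has finite mass, and, as in \cite{LM}, the extreme overlap is where orthogonality is applied.

Several ingredients are borrowed. The reduction to paths of weight $1/2$, and their perturbation by cycles with random signs, are ideas of Bowen, Kun and Sabok \cite{BKS}, who found measurable perfect matchings in one-ended regular bipartite hyperfinite graphs with an invariant probability measure. Our treatment of forests follows Adams \cite{Ad} and Conley and Miller \cite{CM}. The last step is related to Kitaev's observation that the flow of a unitary matrix across a cut is an integer \cite[Appendix C]{Ki}.

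\medskip

{\bf Outline of the paper.} Section \ref{prelim} contains the facts about graphs and matrices that we need. The Key Lemma is proved in Sections \ref{reduction} and \ref{cuts}. Theorems \ref{main}, \ref{parseval} and \ref{gabor} are deduced from it in Section \ref{appl}. Section \ref{examples} gives two examples concerning the hypotheses, and Section \ref{open} lists some open problems.

\section{Preliminaries}\label{prelim}

In Sections \ref{prelim}--\ref{cuts} we fix a unitary kernel $U$. Let $G$ be the bipartite graph on $V$ whose edges are the pairs $e=\{x,y\}$ with $U(x,y)\ne0$, and put $\tau(e)=|U(x,y)|^2$. We identify a graph with its set of edges. The restriction of $U$ to each connected component of $G$ is unitary.

For a set $\Omega$ of vertices in one component, $\partial\Omega$ is the set of edges with exactly one endpoint in $\Omega$. For a countable set $F$ of edges we write $\tau(F)=\sum_{e\in F}\tau(e)$. We define a $\sigma$-finite measure $\nu$ on $G$ by
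$$
\int f\,d\nu=\int_V\sum_{e\ni v}f(e)\,d\mu(v).
$$
A {\it fractional matching} is a Borel function $u:G\to[0,1]$ with $\sum_{e\ni v}u(e)=1$ for all $v$. Thus $\tau$ is one, and we are looking for one with values in $\{0,1\}$. A {\it circulation} is a real Borel function $f$ on $G$ with $\sum_{e\ni v}f(e)=0$ for all $v$, the sums converging absolutely.

\medskip

\noindent{\bf 1. Measurability.} A family of edges or paths is {\it null} if its vertices form a null set. We discard invariant null sets without comment. We use the following standard facts; see \cite{KM}.

By the Lusin--Novikov theorem, the class of $v$ has an enumeration that depends on $v$ in a Borel way. A Borel linear order on $V$ selects a point from every nonempty finite set. The intersection graph on the finite subsets of classes has a countable Borel coloring \cite[Lemma 7.3 and its proof]{KM}. Consequently:
\begin{enumerate}
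\item[(D)] Every Borel family of finite paths or cycles has a maximal vertex-disjoint Borel subfamily. If the family is non-null, then for some $\varepsilon>0$ it has a non-null vertex-disjoint Borel subfamily on whose edges $\tau\ge\varepsilon$.
\end{enumerate}

\medskip

\noindent{\bf 2. Wild lines.} A {\it line} is a two-sided infinite simple path. A Borel family of vertex-disjoint lines is {\it orientable} if a direction can be chosen on each of its lines in a Borel way. It is {\it wild} if no non-null Borel subfamily is orientable. By exhaustion, every such family is the union of an orientable family and a wild one.

\begin{lemma}\label{wild}
Let $L$ be a wild family.
\begin{enumerate}
\item[(a)] A Borel set of vertices or edges meets almost every line of $L$ in a set which is either empty or unbounded in both directions.
\item[(b)] Suppose that some vertices or edges of $L$ carry an arrow pointing along the line, assigned in a Borel way. Suppose that on each line only finitely many pairs of consecutive arrows disagree. Then almost every line carries no arrow.
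\end{enumerate}
\end{lemma}

\begin{proof}
(a) If the intersection is unbounded in exactly one direction, it orients the line. If it is finite and nonempty, it allows us to select one edge of the line, and we direct that edge from $X$ to $Y$. So both cases occur only on a null family.

(b) By (a), almost every line has no disagreement at all. The arrows then orient every line which carries one.
\end{proof}

\medskip

\noindent{\bf 3. Bridges.} An edge of a graph $H$ is a {\it bridge} if it lies on no cycle. The {\it side} of a directed bridge $(v,w)$ is the component containing $w$ after the bridge is deleted. The next lemma is a form of the end selection argument of \cite{Ad}.

\begin{lemma}\label{bridge}
Let $H$ be a Borel subgraph of $G$. There is a Borel function $o$ from the directed bridges of $H$ to $[0,1]$ such that
\begin{enumerate}
\item[(a)] $o(v,w)+o(w,v)=1$;
\item[(b)] $\sum_i o(v_i,w_i)\le1$ whenever the bridges $(v_i,w_i)$ lie in one component of $H$ and have pairwise disjoint sides.
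\end{enumerate}
\end{lemma}

\begin{proof}
Let $r_n(v)$ be the least vertex which is both $\cR_n$-equivalent and $H$-connected to $v$. Put $o_n(v,w)=1$ if $r_n(v)$ lies in the side of $(v,w)$, and $o_n(v,w)=0$ otherwise. Finitely many vertices of one component have the same $r_n$ for large $n$. Hence (a), and (b) for any given finite family, hold for $o_n$ when $n$ is large. By weak compactness and Mazur's lemma, suitable convex combinations of $\{o_m:m\ge n\}$ converge almost everywhere as $n\to\infty$. Their limit has the required properties.
\end{proof}

\medskip

\noindent{\bf 4. Two facts about matrices.} The first fact is classical.

\begin{lemma}\label{diag}
Let $X',Y'$ be countable sets and let $M:\ell^2(Y')\to\ell^2(X')$ be bounded and invertible. Then there is a bijection $\sigma:X'\to Y'$ with $M(x,\sigma(x))\ne0$ for all $x$. Given enumerations of $X'$ and $Y'$, it can be chosen as a Borel function of $M$.
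\end{lemma}

\begin{proof}
Let $N=M^{-1}$ and let $x$ be the first row. Since $\sum_yM(x,y)N(y,x)=1$, there is a first $y$ for which both factors are nonzero. Put $\sigma(x)=y$ and delete this row and column. The remaining matrix is invertible, with bounded inverse
$$
N(y',x')-N(y',x)N(y,x)^{-1}N(y,x').
$$
Next treat the first remaining column in the same way, using $NM=I$. Alternating these two steps exhausts all rows and columns.
\end{proof}

Let $C$ be a component of $G$. On $\ell^2(C)=\ell^2(C\cap X)\oplus\ell^2(C\cap Y)$ consider the self-adjoint unitary operator
$$
\mathcal U=\begin{pmatrix}0&U\\U^*&0\end{pmatrix}.
$$
For $\Omega\subset C$, let $P_\Omega$ be the coordinate projection, and let $U_\Omega$ be the submatrix of $U$ with rows $\Omega\cap X$ and columns $\Omega\cap Y$. The {\it overlap} of $\Omega$ is the operator
$$
D_\Omega=P_{C\setminus\Omega}\,\mathcal U P_\Omega .
$$
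Note that $D_{C\setminus\Omega}=D_\Omega^*$, and that the squared Hilbert--Schmidt norm of $D_\Omega$ is $\tau(\partial\Omega)$.

\begin{lemma}\label{fred}
\begin{enumerate}
\item[(a)] $U_\Omega$ is invertible if and only if $\|D_\Omega\|<1$.
\item[(b)] If $\tau(\partial\Omega)<\infty$, there is a finite set $S\subset\Omega$ such that $D_{\Omega\setminus S}$ is compact and has norm less than one.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T$ be the compression of $\mathcal U$ to $\ell^2(\Omega)$. It is invertible exactly when $U_\Omega$ is. Since $\mathcal U^2=I$, we have $T^2=I-D_\Omega^*D_\Omega$ on $\ell^2(\Omega)$, and (a) follows.

In (b) the operator $D_\Omega$ is compact, so $T$ is Fredholm. Choose a finite set $S\subset\Omega$ such that restriction to $S$ is a bijection from $\ker T$ onto $\mathbb C^S$. The compression $T'$ of $T$ to $\ell^2(\Omega\setminus S)$ is self-adjoint and Fredholm. Suppose that $T'h=0$, and extend $h$ by zero to $S$. Then $Th$ is supported in $S$ and orthogonal to $\ker T$, so $Th=0$. As $h$ vanishes on $S$, we get $h=0$. Hence $T'$ is invertible, and (a) applies. Finally $\tau(\partial(\Omega\setminus S))\le\tau(\partial\Omega)+\#S<\infty$, which gives compactness.
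\end{proof}

\medskip

\noindent{\bf 5. A variational principle.} We use the following case of Stegall's theorem \cite{St}.

\begin{theorem}\label{stegall}
Let $\mathcal E$ be a lower semicontinuous function from the closed unit ball of a real Hilbert space to $\R\cup\{+\infty\}$. Suppose that $\mathcal E$ is bounded below and not identically $+\infty$. Then there is a vector $h$ such that $\mathcal E+\langle h,\cdot\rangle$ attains its minimum on the ball.
\end{theorem}

\section{Proof of Lemma \ref{key}, first part - Reduction to one line}\label{reduction}

\begin{proposition}\label{lines}
There are a wild family $L$ of lines in $G$, possibly empty, and a constant $C_0$ such that:
\begin{enumerate}
\item[(1)] the vertices outside $L$ have a Borel perfect matching in $G$;
\item[(2)] every bounded circulation $f$ with $|f|\le\tau$ on $G\setminus L$ satisfies $\int_L|f|\,d\nu\le C_0$.
\end{enumerate}
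\end{proposition}

\begin{proof}
{\it Step 1: An extreme fractional matching.} Every fractional matching $u$ has $\int u\,d\nu=1$, and so lies in the unit ball of $L^2(\nu)$. Choose sets $G_n\uparrow G$ of finite measure with $\int_{G\setminus G_n}\tau\,d\nu\le2^{-n}$, and let $w=\sum_n\chi_{G\setminus G_n}$. Then $\int w\tau\,d\nu<\infty$, and each set $\{w\le R\}$ has finite measure. Put $\phi(t)=\min(t,1-t)$ and
$$
\mathcal E(u)=\int\big(\phi(u)-u^2+wu\big)\,d\nu
$$
for fractional matchings $u$. Put $\mathcal E=+\infty$ elsewhere on the ball.

We have $\mathcal E\ge-1$ and $\mathcal E(\tau)<\infty$. Suppose that $u_n\to u$ in $L^2(\nu)$ with $\mathcal E(u_n)$ bounded. Then $\int wu_n\,d\nu$ is bounded, so $u_n\to u$ in $L^1(\nu)$ and $u$ is a fractional matching. Fatou's lemma now gives $\mathcal E(u)\le\liminf\mathcal E(u_n)$. By Theorem \ref{stegall}, for some $h\in L^2(\nu)$ there is a fractional matching $\rho$ minimizing
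\begin{equation}\label{energy}
\int\phi(u)\,d\nu+Q(u),\qquad\text{where }\ Q(u)=\int\big(-u^2+wu+hu\big)\,d\nu .
\end{equation}
This functional is strictly concave on the set where it is finite.

Let $H=\{e:0<\rho(e)<1\}$. Every vertex of $H$ has degree at least two in $H$, and the edges with $\rho=1$ match all the other vertices. Moreover $H$ is a forest. Otherwise (D) gives a non-null family of disjoint cycles in $H$. They have even length. On each of them let $f$ be alternately plus and minus the least value of $\rho$ on that cycle, and let $f=0$ elsewhere. Then $\rho\pm f$ are fractional matchings bounded by $2\rho$. By strict concavity one of them has a smaller value of (\ref{energy}) than $\rho$, a contradiction.

{\it Step 2: Matching the forest.} Apply Lemma \ref{bridge} to $H$. The edges leaving a vertex $v$ have disjoint sides, so
\begin{equation}\label{out}
\sum_{v'}o(v,v')\le1 .
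\end{equation}
Hence the edges with $o=1/2$ form vertex-disjoint paths. Let $L_0$ be the wild part of the family of lines among them. Give a direction to each of the other paths in a Borel way, and direct each edge with $o\neq1/2$ so that $o>1/2$. Now all edges of $H\setminus L_0$ are directed. By (\ref{out}), every vertex has at most one outgoing edge, and the vertices of $L_0$ have none.

Call a vertex of $L_0$ a {\it branch vertex} if it has an edge in $H\setminus L_0$. Let $L$ consist of the lines of $L_0$ which do not have branch vertices in both $X$ and $Y$. On a line of $L_0\setminus L$, Lemma \ref{wild}(a) shows that the branch vertices fall into finite runs, lying alternately in $X$ and in $Y$. Select one vertex from each run. Between consecutive selected vertices there is an even number of vertices, and we match these along the line.

Let $V'$ consist of the selected vertices and the vertices of $H$ outside $L_0$. Each $v\in V'$ has an incoming edge. Choose one, and call its tail $c(v)$. Then $c(v)$ is not on $L_0$, and $c:V'\to V'$ is injective because no vertex has two outgoing edges. The Schr\"oder--Bernstein construction, applied to the restrictions of $c$ to $V'\cap X$ and $V'\cap Y$, gives a Borel perfect matching of $V'$. This proves (1).

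{\it Step 3: $\rho=1/2$ on $L$.} Write a line of $L$ as $\dots,x_k,y_k,x_{k+1},\dots$, where, say, no $y_k$ is a branch vertex. Put $a_k=\rho(\{x_k,y_k\})$. Then $\rho(\{y_k,x_{k+1}\})=1-a_k$, and summing at $x_{k+1}$ gives $a_{k+1}\le a_k$. At each $y_k$ with $a_k\ne1/2$, place an arrow pointing along the heavier of its two edges. This rule does not depend on the direction in which the line was written, and the arrows change direction at most once. By Lemma \ref{wild}(b) there are no arrows. The case in which no $x_k$ is a branch vertex is symmetric.

{\it Step 4: Proof of (2).} Let $f$ be as in (2). Take $0<\lambda\le1/2$ with $\lambda\sup|f|\le1/4$, and put $u=(1-\lambda)\rho+\lambda\tau$. Since $u\ge1/4$ on $L$ and $u\ge\lambda\tau$ everywhere, $u\pm\lambda f$ are fractional matchings bounded by $2u$. The function $\phi$ is concave and $1$-Lipschitz, and $\phi(t)=\frac12-|t-\frac12|$. By Step 3,
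$$
\tfrac12\big(\phi(u+\lambda f)+\phi(u-\lambda f)\big)\le\phi(\rho)+\lambda|\tau-\rho|-\lambda|f|\chi_L .
$$
Also $Q$ is concave and $Q(u)$ is a quadratic polynomial in $\lambda$. So
$$
\tfrac12\big(Q(u+\lambda f)+Q(u-\lambda f)\big)\le Q(u)\le Q(\rho)+C_1\lambda,
$$
with $C_1$ independent of $f$ and $\lambda$. Since $\rho$ minimizes (\ref{energy}) and $\int|\tau-\rho|\,d\nu\le2$, we obtain $\int_L|f|\,d\nu\le C_1+2$.
\end{proof}

We fix this family $L$. Note that $\nu(L)\le2$.

\begin{proposition}\label{one}
Almost every component of $G$ contains at most one line of $L$.
\end{proposition}

\begin{proof}
A {\it rung} is a finite path in $G$ whose endpoints lie on different lines of $L$ and whose other vertices are not on $L$. If the proposition fails, then (D) gives a non-null family $\mathcal P$ of vertex-disjoint rungs on whose edges $\tau\ge\varepsilon>0$. Let $L'$ be the family of lines touched by $\mathcal P$. Then $\nu(L')>0$, and by Lemma \ref{wild}(a) each line of $L'$ is touched infinitely often.

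Fix $N\geq1$. We can split $\mathcal P$ into Borel families $\mathcal P_1,\dots,\mathcal P_N$ so that, if $L_i$ denotes the lines touched by $\mathcal P_i$,
\begin{equation}\label{split}
\sum_{i=1}^N\nu(L_i)\ge\tfrac12N\nu(L').
\end{equation}
To see this, take a refining sequence of finite Borel partitions of $\mathcal P$ which separates points. Give each cell an independent uniform label in $\{1,\dots,N\}$. The number of cells touching a given line of $L'$ tends to infinity. So the probability that the line is touched by the label $i$ tends to one, and (\ref{split}) holds for some labeling of some partition.

Let $H_i$ be the graph formed by $L_i$ and $\mathcal P_i$. Each of its components contains at least two lines.

{\it Claim: No edge of $L_i$ is a bridge of $H_i$.}

Apply Lemma \ref{bridge} to $H_i$. Suppose that a line contains bridges, and direct them all the same way. By (a) and (b) of that lemma, $o$ is non-increasing along them. So the directed bridges with $o>1/2$ form a system of arrows which changes direction at most once. By Lemma \ref{wild}, $o=1/2$ on all bridges of the line, and these bridges are unbounded in both directions.

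Suppose that two lines in one component of $H_i$ contain bridges. Join them by a finite path. On each of the two lines take two bridges enclosing all the vertices of this path on that line, and direct them outward. The four sides are pairwise disjoint, so Lemma \ref{bridge}(b) gives $2\le1$.

Suppose next that exactly one line $\ell$ in a component contains bridges, and let $\ell'$ be another line there. After the bridges on $\ell$ are deleted, the component of $\ell'$ meets $\ell$ in a nonempty finite interval. Let $v$ be the least vertex of that interval. Select the first vertex of $\ell'$ in the enumeration of the class of $v$. This is a Borel choice of one vertex on each such $\ell'$, contrary to Lemma \ref{wild}(a). The claim follows.

By the claim, for large $n$ the edges of $L_i$ that lie on a cycle of $H_i$ within one $\cR_n$-class have measure at least $\nu(L_i)/2$. In a finite graph, a uniformly random subgraph with all degrees even contains each edge lying on a cycle with probability $1/2$. Disintegrate $\nu|_{L_i}$ over the $\cR_n$-classes, and choose in each class an even subgraph of $H_i$ of largest mass. Decompose it into edge-disjoint cycles and put alternating signs on each cycle. We obtain a circulation $f_i$, supported in $H_i$ and with values in $\{0,\pm1\}$, such that
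$$
\int_L|f_i|\,d\nu\ge\nu(L_i)/4 .
$$
The rungs are disjoint. So for every choice of signs, $f=\varepsilon\sum_i\pm f_i$ satisfies $|f|\le\tau$ off $L$. Averaging Proposition \ref{lines}(2) over the signs, and using Khintchine's inequality and (\ref{split}), we get
$$
C_0\ge\frac{\varepsilon}{\sqrt2}\int_L\Big(\sum_if_i^2\Big)^{1/2}d\nu\ge\frac{\varepsilon}{\sqrt{2N}}\sum_i\int_L|f_i|\,d\nu\ge\frac{\varepsilon\sqrt N}{8\sqrt2}\,\nu(L').
$$
This is false for large $N$.
\end{proof}

\section{Proof of Lemma \ref{key}, second part - The extreme overlap}\label{cuts}

The components of $G$ which contain no line of $L$ are matched by Proposition \ref{lines}(1). By Proposition \ref{one}, we may now assume that each component $C$ contains exactly one line $\ell$ of $L$. On these components we construct a new matching.

A {\it cut} at an edge $e\in\ell$ is a partition of $C$ into two sets, each containing one of the two halves of $\ell\setminus\{e\}$. For notation we give $\ell$ a direction and describe a cut by its left part $\Omega$. Since $L$ is wild, the cuts we finally choose must not depend on this direction.

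\begin{lemma}\label{finite}
Almost every edge of $L$ has a cut with $\tau(\partial\Omega)<\infty$.
\end{lemma}

\begin{proof}
Choose a Borel map $\pi_0$ which sends each vertex to a vertex of the line in its component and fixes the vertices of $L$. Choose a Borel map $\iota:V\to\{0,1,2,\dots\}$ which is injective on each fiber of $\pi_0$ and vanishes on $L$. Fix $n$, and divide the lines into maximal intervals $J$ contained in one $\cR_n$-class. The sets
$$
F_J=\{v:\pi_0(v)\in J,\ \iota(v)\le n\}
$$
are finite and disjoint. As $n\to\infty$, a given edge $e\in L$ eventually lies inside an interval $J$, and the corresponding sets $F_J$ increase to its component.

Write $J=\{t_1,\dots,t_m\}$ in order, starting from the lesser endpoint. Consider antisymmetric functions $\theta(v,v')$ on the edges of $G\setminus L$ inside $F_J$, with $|\theta|\le\tau$ and with zero net outflow at each vertex of $F_J\setminus J$. Let $s_k$ be the total net outflow from $t_1,\dots,t_k$. Among the functions maximizing $s_1+\dots+s_{m-1}$, take the one of least Euclidean norm.

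Let $F_k$ be the set of vertices of $F_J$ which can be reached from $\{t_1,\dots,t_k\}$ along these edges by steps $(v,v')$ with $\theta(v,v')<\tau(\{v,v'\})$. It contains no $t_j$ with $j>k$. Otherwise we could send a little more flow from some $t_i$ with $i\le k$ to $t_j$. This would increase $s_i,\dots,s_{j-1}$ and leave the other sums unchanged. All edges leaving $F_k$ are saturated, so
\begin{equation}\label{mincut}
s_k=\tau\big(\{\text{edges of $G\setminus L$ between $F_k$ and $F_J\setminus F_k$}\}\big).
\end{equation}

Now return the amount $s_k$ from $t_{k+1}$ to $t_k$ along the line, for each $k<m$. The resulting flow is conserved at every vertex. Its values in the direction from $X$ to $Y$ therefore define a circulation $f_n$, with $|f_n|\le\tau$ off $L$ and $|f_n(\{t_k,t_{k+1}\})|=s_k$. It is bounded on the union of the sets $F_J$ of size at most $R$. Applying Proposition \ref{lines}(2) to this part and letting $R\to\infty$, we get $\int_L|f_n|\,d\nu\le C_0$.

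By Fatou's lemma, $\liminf_n|f_n(e)|<\infty$ for almost every $e\in L$. Fix such an edge. Pass to a subsequence along which $|f_n(e)|$ is bounded and the partitions $\{F_k,F_J\setminus F_k\}$ belonging to $e$ converge pointwise. The limit is a cut at $e$. By (\ref{mincut}) and Fatou's lemma, its boundary has finite mass.
\end{proof}

We next select one cut at each edge, in such a way that the selected cuts do not cross.

\begin{proposition}\label{extreme}
There is a Borel map $\pi$, sending each vertex to a vertex of the line in its component and fixing the vertices of $L$, such that $\tau(\partial\,\pi^{-1}(I))<\infty$ for every half-line $I$ of $L$.
\end{proposition}

\begin{proof}
Let $E_0=G,E_1,E_2,\dots$ be a countable algebra generating the Borel subsets of $G$. Give each cut the cost
$$
\mathbf c(\Omega)=\big(\tau(\partial\Omega\cap E_0),\ \tau(\partial\Omega\cap E_1),\ \dots\big),
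$$
and order the costs lexicographically. The cuts at $e$ form a compact subset of $\{0,1\}^C$, on which each coordinate of $\mathbf c$ is lower semicontinuous. Minimizing the coordinates one after another gives a decreasing sequence of nonempty compact sets. So there is a cut of least cost. Its cost is finite by Lemma \ref{finite}.

This extreme cut is unique. Indeed, its cost determines the finite measure $\sum_{e'\in\partial\Omega}\tau(e')\delta_{e'}$, and hence the set $\partial\Omega$. As $C$ is connected, $\partial\Omega$ determines the partition. In particular the extreme cut does not depend on the direction of $\ell$. It is a Borel function of $e$, since the successive sets of minimizers are Borel with compact sections.

Write $\ell=(t_k)_{k\in\Z}$, and let $\Omega_k$ be the left part of the extreme cut at $\{t_k,t_{k+1}\}$. If $j<k$, then $\Omega_j\cap\Omega_k$ is a cut at $\{t_j,t_{j+1}\}$ and $\Omega_j\cup\Omega_k$ is a cut at $\{t_k,t_{k+1}\}$. Checking one edge at a time shows that
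$$
\mathbf c(\Omega_j\cap\Omega_k)+\mathbf c(\Omega_j\cup\Omega_k)\le\mathbf c(\Omega_j)+\mathbf c(\Omega_k)
$$
in every coordinate, and therefore lexicographically. Minimality and uniqueness give $\Omega_j\cap\Omega_k=\Omega_j$. Thus the sets $\Omega_k$ increase with $k$.

Call a vertex {\it remote to the left} if it lies in every $\Omega_k$, and {\it remote to the right} if it lies in none. Suppose that the remote vertices form a non-null set. By (D) there is a non-null family of disjoint paths from remote vertices to $L$, with $\tau\ge\varepsilon>0$ on their edges. At the last vertex of each path put an arrow pointing in the direction in which its first vertex is remote. A path crosses $\partial\Omega_0$ if it ends at some $t_k$ with $k>0$ and has a left arrow, or ends at some $t_k$ with $k\le0$ and has a right arrow. There are at most $\tau(\partial\Omega_0)/\varepsilon$ such paths. So only finitely many consecutive arrows disagree, which contradicts Lemma \ref{wild}(b).

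Hence each vertex $v$ lies in exactly one set $\Omega_k\setminus\Omega_{k-1}$, and we put $\pi(v)=t_k$. Reversing the direction of $\ell$ gives the same map.
\end{proof}

So far we have used only that $\tau$ is a fractional matching. Orthogonality enters now.

\begin{proof}[Proof of Lemma \ref{key}]
Let $e\in L$, and consider the cut at $e$ defined by $\pi$. By Lemma \ref{fred}(b), we can move finitely many vertices across it to obtain a partition $\{\Omega_e,C\setminus\Omega_e\}$ whose overlap is compact and has norm less than one. We move the first finite set that works, in an enumeration based at the endpoint of $e$ in $X$.

Let $N_e(r)$ be the preimage under $\pi$ of the vertices of $\ell$ within distance $r$ of $e$. These sets increase to $C$. By compactness of the overlap, there are a rational $\delta>0$ and an integer $r$ such that $N_e=N_e(r)$ contains the moved vertices and
\begin{equation}\label{local}
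\|D\|\le1-3\delta,\qquad\|DP_{C\setminus N_e}\|\le\delta\qquad\text{for } D=D_{\Omega_e}\text{ and }D=D_{\Omega_e}^* .
\end{equation}
On each line take the first pair $(\delta,r)$, in a fixed enumeration, which works for some edge of that line. Among the edges for which it works, use (D) to choose a maximal Borel set $Z$ such that the sets $N_z$, $z\in Z$, are disjoint. By Lemma \ref{wild}(a), $Z$ is unbounded in both directions on every line.

Let $\Omega_z$ denote the left part. Since the moved vertices lie in the disjoint sets $N_z$, the sets $\Omega_z$, $z\in Z$, still increase from $\emptyset$ to $C$. So $C$ is partitioned into the pieces
$$
K=\Omega_{z'}\setminus\Omega_z,\qquad z<z'\text{ consecutive in }Z,
$$
and these pieces do not depend on the direction of $\ell$. For $h\in\ell^2(K)$ we have
$$
\|D_Kh\|^2=\|D_{\Omega_z}^*h\|^2+\|D_{\Omega_{z'}}h\|^2 .
$$
By (\ref{local}), the two norms on the right are at most $(1-3\delta)\|P_{N_z}h\|+\delta\|h\|$ and $(1-3\delta)\|P_{N_{z'}}h\|+\delta\|h\|$. As $N_z\cap N_{z'}=\emptyset$, it follows that
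$$
\|D_K\|\le1-3\delta+\sqrt2\,\delta<1 .
$$
By Lemma \ref{fred}(a), $U_K$ is invertible.

Each piece $K$ is determined by the pair $\{z,z'\}$. So we can enumerate it in a Borel way, using the enumeration based at the least endpoint of these two edges. Lemma \ref{diag} now gives a perfect matching of each piece, depending on the piece in a Borel way. The union of these matchings is the required bijection.
\end{proof}

\section{Proof of Theorems \ref{main}, \ref{parseval} and \ref{gabor} - Common fundamental domains}\label{appl}

We need the following known form of the orthogonality relations, whose short proof we include.

\begin{lemma}\label{orth}
Let $\Psi$ be an orthonormal wavelet and put $\Delta_j=\Z^d\cap B^j\Z^d$. If $j\ne0$ or $l\ne l'$, then
\begin{equation}\label{rows}
\sum_{k\in\Delta_j}\wpsi_l(\xi+k)\,\overline{\wpsi_{l'}(B^{-j}(\xi+k))}=0\quad a.e.
\end{equation}
\end{lemma}

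\begin{proof}
The function $F(\xi)=\wpsi_l(\xi)\overline{\wpsi_{l'}(B^{-j}\xi)}$ is integrable. By orthogonality, $\widehat F$ vanishes on $\Z^d+A^{-j}\Z^d$, and hence on the closure of this group. That closure is the annihilator of $\Delta_j$. So the $\Delta_j$-periodization of $F$, which lies in $L^1(\R^d/\Delta_j)$, has zero Fourier transform.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal G$ be the group of affine maps generated by $B$ and the integer translations. It is countable and solvable, hence amenable. By the theorem of Connes, Feldman and Weiss \cite{CFW}, the orbit relation of a nonsingular action of a countable amenable group is hyperfinite. This applies to $\mathcal G$ acting on $\R^d$.

By (\ref{cald}), $B^j\ne I$ for $j\ne0$. An affine map other than the identity fixes only a null set. So we may work on a conull $\mathcal G$-invariant Borel set on which the action is free, the functions $\wpsi_l$ are Borel, and (\ref{trans}), (\ref{cald}) and (\ref{rows}) hold everywhere.

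Let $X=\{1,\dots,q\}\times\R^d/\Z^d$, and let $Y$ be the set of orbits $[\xi]=\{B^j\xi:j\in\Z\}$. On each orbit the summable sequence $\sum_l|\wpsi_l(B^j\xi)|^2$ attains its maximum for a last time. This identifies $Y$ with a Borel subset of $\R^d$. Identifying $\R^d/\Z^d$ with $[0,1)^d$, we obtain a finite-to-one map $X\sqcup Y\to\R^d$. Let $\cR$ be the pullback of the orbit relation of $\mathcal G$, and let $\mu$ be a probability measure equivalent to Lebesgue measure on each part. Then $\cR$ is nonsingular and hyperfinite.

By freeness, a coset of $\Z^d$ and a $B$-orbit have at most one common point. So we can define
\begin{equation}\label{kernel}
U\big((l,\xi+\Z^d),[\xi]\big)=\wpsi_l(\xi),
\end{equation}
with $U=0$ on all other pairs. The rows have norm one by (\ref{trans}), and the columns have norm one by (\ref{cald}).

Suppose that the supports of two distinct rows meet. We may write these rows as $(l,\xi+\Z^d)$ and $(l',B^{-j}\xi+\Z^d)$, where $j\ne0$ or $l\ne l'$. Their common columns come from equations
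$$
\xi+k=B^i(B^{-j}\xi+k'),\qquad k,k'\in\Z^d,\ i\in\Z .
$$
By freeness, such an equation holds exactly when $i=j$ and $k=B^jk'$. Hence the inner product of the two rows is the sum in (\ref{rows}), which is zero. On each class, therefore, $UU^*=I$. Then $U^*U$ is an orthogonal projection whose diagonal entries are all one, so $U^*U=I$.

Let $\sigma$ be given by the Key Lemma, and put
$$
W_l=\{\xi:\sigma(l,\xi+\Z^d)=[\xi]\}\subset\supp\wpsi_l .
$$
Each coset of $\Z^d$ meets each $W_l$ exactly once. Since $\sigma$ is bijective, each $B$-orbit meets exactly one $W_l$, and meets it once. So $W_1,\dots,W_q$ is a wavelet set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{parseval}]
By \cite{CCMW}, a Parseval wavelet for an expansive matrix satisfies, for every $\alpha\in\Z^d$,
\begin{equation}\label{cols}
\sum_{l=1}^q\ \sum_{j:\,B^{-j}\alpha\in\Z^d}\wpsi_l(B^{-j}\xi)\,\overline{\wpsi_l(B^{-j}(\xi+\alpha))}=\delta_{\alpha,0}\quad a.e.
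\end{equation}
The case $\alpha=0$ is (\ref{cald}), so we can define $X$, $Y$ and $U$ as in (\ref{kernel}). Two columns whose supports meet have the form $[\xi]$ and $[\xi+\alpha]$ with $\alpha\in\Z^d$. By freeness, their inner product is the left side of (\ref{cols}). Thus $U^*U=I$ on each class.

Let $X_1,Y_1$ be new copies of $X,Y$, and extend $\cR$ to them. The matrix
$$
\begin{pmatrix}U&I-UU^*\\0&U^*\end{pmatrix},
$$
with rows $X\sqcup Y_1$ and columns $Y\sqcup X_1$, is a unitary kernel. A perfect matching in its support must match every element of $Y$ with an element of $X$. Define $W_l$ from this part of the matching as before. Each $B$-orbit is used exactly once, and each coset is used at most once by each $W_l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gabor}]
By the density and duality theorems for Gabor systems (see \cite[Sections 1 and 3]{LM}), $\Lambda$ and $\Gamma$ have the same covolume $\kappa$, and $g$ is also an orthonormal window for $\Gamma\times\Lambda^\perp$. Orthonormality gives
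\begin{equation}\label{walnut}
\kappa\sum_{\gamma\in\Gamma}g(x+\gamma)\overline{g(x+\gamma+a)}=\delta_{a,0}\quad a.e.,\qquad a\in\Lambda,
\end{equation}
and the same identity holds with $\Lambda$ and $\Gamma$ exchanged. Let $\Delta=\Lambda\cap\Gamma$ and define
$$
h_\omega(x)=\sqrt\kappa\sum_{t\in\Delta}g(x+t)e^{2\pi i\langle\omega,x+t\rangle}.
$$
For almost every $x$ the series converges locally in $L^2(d\omega)$, and the result is $\Delta$-periodic in $x$. Comparing Fourier coefficients in $\omega$ and using (\ref{walnut}), we find that
$$
\sum_{\gamma\in\Gamma/\Delta}h_\omega(x+\gamma)\overline{h_\omega(x+\gamma+a)}=\chi_\Delta(a),\qquad a\in\Lambda,
$$
for almost every $(x,\omega)$. Again the lattices may be exchanged. Fix $\omega$ for which all these identities hold for almost every $x$.

Put $X=\R^d/\Gamma$, $Y=\R^d/\Lambda$ and $U(x+\Gamma,x+\Lambda)=h_\omega(x)$, with $U=0$ on pairs of disjoint cosets. This is well defined, because two such cosets that meet do so in a coset of $\Delta$. The identities above say that $U$ is a unitary kernel for the relation induced by the abelian group $\Lambda+\Gamma$. This relation is hyperfinite by \cite{CFW}. The Key Lemma gives a Borel family of $\Delta$-cosets on which $h_\omega\ne0$, with exactly one in each coset of $\Gamma$ and exactly one in each coset of $\Lambda$. Each of them contains a point where $g\ne0$. Selecting one such point from each gives the required set.
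\end{proof}

\section{Examples}\label{examples}

The first example is essentially due to Laczkovich \cite{Lac}. It shows that a fractional matching is not enough in the Key Lemma.

\begin{example}\label{exlac}
Let $\alpha$ be irrational, and consider the reflections $s(t)=-t$ and $s'(t)=\alpha-t$ of $\R/\Z$. Let $X$ and $Y$ be their orbit spaces, and let each $t$ be an edge joining its two orbits. The constant $1/2$ is a fractional matching, but there is no measurable perfect matching.
\end{example}

\begin{proof}
A perfect matching is a set $M\subset\R/\Z$ such that $sM$ and $s'M$ both equal the complement of $M$. It has measure $1/2$ and is invariant under rotation by $\alpha$. This contradicts ergodicity.
\end{proof}

Here neighboring rows overlap in a single point, so no unitary kernel has this support. This is the mechanism of \cite{LM} in its simplest form.

The second example shows that Theorem \ref{main} needs a hypothesis. It uses a partition into arithmetic progressions of small total density. This device was used for generalized shift-invariant systems by Bownik and Rzeszotnik \cite{BR04} and by F\"uhr and Lemvig \cite{FL}.

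\begin{example}\label{exdet}
Let $A=\operatorname{diag}(2,1/2)$. There is an orthonormal wavelet $\psi\in L^2(\R^2)$ for $A$. It does not satisfy (\ref{cald}), and $A$ has no wavelet set.
\end{example}\begin{proof}
Enumerate $\Z^2$. For $m=0,1,2,\dots$, let $(n_m,p_m)$ be the first point outside $\Pi_0\cup\dots\cup\Pi_{m-1}$, and put $\Pi_m=(n_m+2^m\Z)\times\{p_m\}$. The earlier sets are invariant under translation by $(2^m,0)$, so $\Pi_m$ is disjoint from them. Thus the sets $\Pi_m$ partition $\Z^2$.

The functions $e_{n,p}(t)=\chi_{[n,n+1)}(t)e^{2\pi ipt}$ form an orthonormal basis of $L^2(\R)$. Let $\mathcal F_m$ be the closed span of those with $(n,p)\in\Pi_m$, so that $\bigoplus_m\mathcal F_m=L^2(\R)$. Write $\mathcal Df(t)=\sqrt2f(2t)$ and $\beta_m=\mathcal D^me_{n_m,p_m}$. The integer translates of $\beta_m$ form an orthonormal basis of $\mathcal D^m\mathcal F_m$.

Let $S=\{\xi:1/4\le|\xi|<1/2\}$, and let $\mathcal H_n\subset L^2(\R)$ consist of the functions with Fourier support in $2^nS$. Define
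$$
\psi(x_1,x_2)=\sum_{m\ge0}\alpha_m(x_1)\beta_m(x_2),\qquad\widehat{\alpha_m}=\chi_{2^{-m}S}.
$$
The sets $2^{-m}S$ partition $[-1/2,1/2]$. Take the Fourier transform in the first variable and, over $2^{-m}S$, expand in the translates of $\beta_m$ in the second. This identifies
$$
\mathcal W_0=\bigoplus_{m\ge0}\mathcal H_{-m}\otimes\mathcal D^m\mathcal F_m
$$
with $L^2[-1/2,1/2]\otimes\ell^2(\Z)$, and it sends $\psi(\cdot-k)$ to $e^{-2\pi ik_1\xi}\otimes\delta_{k_2}$. So the integer translates of $\psi$ form an orthonormal basis of $\mathcal W_0$.

Dilation by $A$ is the operator $\mathcal D\otimes\mathcal D^{-1}$. Its $j$-th power maps $\mathcal W_0$ onto $\bigoplus_m\mathcal H_{j-m}\otimes\mathcal D^{m-j}\mathcal F_m$. With $n=j-m$, we see that these spaces are mutually orthogonal and have sum
$$
\bigoplus_{n\in\Z}\mathcal H_n\otimes\mathcal D^{-n}\Big(\bigoplus_{m\ge0}\mathcal F_m\Big)=L^2(\R^2).
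$$
Hence $\psi$ is an orthonormal wavelet.

The strip $S\times\R$ is a fundamental domain of $B$, and $\det B=1$. Integrating (\ref{cald}) over this strip would give $\|\psi\|^2=\infty$. The same argument applies to the indicator functions of a wavelet set, so there is none.
\end{proof}

\section{Discussions and Open problems}\label{open}

Theorem \ref{main} settles Larson's problem for orthonormal wavelets with expansive dilations. We close with three questions that our method does not answer.

\subsection{Riesz wavelets}
Lemma \ref{diag} needs only an invertible matrix. However, Section \ref{reduction} starts from the fractional matching $|U|^2$, which requires normalized rows and columns.

\begin{problem}
Does the Key Lemma hold for kernels that are bounded and invertible on each class? Does the frequency support of every dyadic Riesz wavelet contain a wavelet set?
\end{problem}

\subsection{Non-expansive dilations}
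Bownik and Speegle \cite{BS} characterized the matrices that have a wavelet set with $q=1$. By Theorem \ref{main}, these are also the matrices that have an orthonormal wavelet with one generator satisfying (\ref{cald}). By Example \ref{exdet}, the class of matrices with an orthonormal wavelet is strictly larger.

\begin{problem}
Characterize the matrices that have an orthonormal wavelet but no wavelet set.
\end{problem}

\subsection{Beyond hyperfinite relations}
Hyperfiniteness was used in Lemma \ref{bridge} and in the construction of circulations. We do not know whether the Key Lemma holds for every countable nonsingular equivalence relation.

\end{document}
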